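# Krieger's type of nonsingular Gaussian actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that the nonsingular Gaussian actions generated by an arbitrary affine isometric action of a countable group are of stable Krieger's type $III_1$ below a critical value of the scaling parameter and have an equivalent $\sigma$-finite invariant measure above it. This settles a problem of Arano, Isono and Marrakchi. For proper actions and for single transformations the dichotomy persists at the critical value. In general it does not: an ergodic Gaussian action of type $III_0$ is constructed. The types $III_\lambda$, $0<\lambda<1$, never occur. Optimal bounds for the critical value are found, and it is shown that a conservative Gaussian transformation with weakly mixing linear part need not be ergodic.

## 0. Introduction

An action $\alpha$ of a countable group $G$ by affine isometries $h\mapsto\pi_gh+c_g$ of a real Hilbert space generates a nonsingular action $\widehat\alpha$ of $G$ on a Gaussian probability space [ArIsMa]. Replacing $c$ with $tc$ gives a family $\widehat\alpha^t$, $t>0$, which is conservative for $t<t_{\rm diss}$ and totally dissipative for $t>t_{\rm diss}$. Our aim is to find Krieger's type of these actions. The following answer was suggested by Arano, Isono and Marrakchi (see the discussion after [ArIsMa, Theorem C]).

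**Conjecture.** *If $\pi$ is mixing and $\alpha$ has no fixed point then $\widehat\alpha^t$ is of type $III_1$ for every $t<t_{\rm diss}$.*

They showed that these actions are weakly mixing, and that they are of type $III_0$ or $III_1$ for $t<t_{\rm diss}/\sqrt2$. They proved the conjecture for evanescent actions and for actions on trees. Danilenko and Lemańczyk [DaLe, Theorem 0.4] obtained type $III_1$ for $G=\mathbb Z$ and mildly mixing $\pi$. Marrakchi and Vaes [MaVa, Theorem B] determined, for every $\alpha$ and all but one $t$, whether $\widehat\alpha^t$ is of type $III$, and excluded the types $III_\lambda$, $0<\lambda<1$, away from that value. They obtained type $III_1$ under additional hypotheses. In general, type $III_0$ was not ruled out even for proper actions.

We call a nonsingular action *semifinite* if it has an equivalent $\sigma$-finite invariant measure. Type $III_1$ does not presuppose ergodicity here: it means that almost every ergodic component is of type $III_1$. The type is *stable* if it survives direct products with probability preserving actions.

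**Theorem 0.1.** *For every affine isometric action $\alpha$ of a countable group there is $t_c\in[0,+\infty]$ such that $\widehat\alpha^t$ is of stable type $III_1$ for $0<t<t_c$ and semifinite for $t>t_c$.*

*Suppose that $\alpha$ is proper, or that $\pi$ is mixing and $\alpha$ has no fixed point. Then for every $t>0$, the critical value included, $\widehat\alpha^t$ is either totally dissipative or of stable type $III_1$. In particular, the Conjecture is true.*

The proof has two main ingredients.

- Suppose that a point returns to a set under an element $g$ with large $\|c_g\|$. A Gaussian noise of size $1/\|c_g\|$ usually preserves the return, by Stein's pointwise theorem, but it spreads the logarithm of the Radon–Nikodym derivative over the whole line.
- If there are no such long returns, then on some invariant affine subspace the closure $L$ of $G$ is locally compact. The invariant measure is built from the Haar measure of $L$.

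If $L$ is unimodular then the dichotomy holds at $t_c$ too (Theorem 2.7). Otherwise it can fail, and the complete list of types is as follows.

**Theorem 0.2.** *The Krieger types of ergodic nonsingular Gaussian actions of countable groups (over nonzero Hilbert spaces) are exactly $II_1$, $II_\infty$, $III_0$ and $III_1$.*

Now let $T_{(f,V)}$ be the Gaussian transformation generated by a single isometry $h\mapsto Vh+f$. It turns out that mild mixing in [DaLe, Theorem 0.4] is irrelevant for the type, while for ergodicity it cannot be relaxed to weak mixing.

**Theorem 0.3.** *If $f$ is not a $V$-coboundary then $T_{(f,V)}$ is either totally dissipative or of stable type $III_1$. There are $V$ with continuous spectrum and $f$ such that $T_{(tf,V)}$ is conservative and non-ergodic for every $t>0$.*

Finally we locate the phase transition of a proper action. Let $N(r)$ be the number of $g$ with $\|c_g\|\le r$, and let $\delta:=\limsup_{r\to\infty} r^{-2}\log N(r)$ be the Poincaré exponent. The known bounds are $\sqrt{2\delta}\le t_{\rm diss}\le2\sqrt{2\delta}$ ([ArIsMa, Theorem B], [DaLe, Proposition 3.14]). Whether the upper one is always an equality was left open in [ArIsMa]. With $\mu$ the Gaussian measure, put
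$$W(r):=\int\max_{\|c_g\|\le r}\langle x,c_g\rangle\,d\mu(x).$$

**Theorem 0.4.** *If $\alpha$ is proper then*
$$2\sqrt\delta\ \le\ t_{\rm diss}=2\limsup_{r\to\infty}\frac{W(r)}{r^2}\ \le\ 2\sqrt{2\delta}.$$
*Both bounds are attained with $0<\delta<\infty$.*

Section 1 contains definitions. Theorem 0.1 is proved in Section 2 and Theorem 0.2 in Section 3. Section 4 is devoted to Theorem 0.3. In Section 5 we prove Theorem 0.4 and settle the critical case for groups acting on trees, which is left open in [ArIsMa, Theorem A]. We do not decide whether a conservative action with mixing $\pi$ must be ergodic at $t=t_{\rm diss}$.

## 1. Gaussian actions and their cores

### 1.1. Nonsingular Gaussian actions

Let $H$ be a separable real Hilbert space. We fix an orthonormal basis and regard $H$ as a subspace of $X:=\mathbb R^{\dim H}$. Let $\mu$ be the product of standard normal distributions on $X$. For $x\in X$ and $h\in H$ put
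$$\langle x,h\rangle:=\limsup_n\sum_{i\le n}x_ih_i,\qquad \exp_h(x):=e^{\langle x,h\rangle-\|h\|^2/2},\qquad \mu_h:=\exp_h\cdot\,\mu .$$
Then $\mu_h$ is the translate of $\mu$ by $h$. The map $h\mapsto\exp_h\in L^2(\mu)$ is continuous, its range is total, and $\|\exp_h\|_2=e^{\|h\|^2/2}$.

Let $\alpha$ be an action $gh=\pi_gh+c_g$ of a countable group $G$ by affine isometries of $H$. Each $\pi_g$ extends to a $\mu$-preserving transformation of $X$ which is linear on a subspace of full measure. The Gaussian action $\widehat\alpha$ is given by $gx=\pi_gx+c_g$, and $g$ carries $\mu_h$ to $\mu_{gh}$ (see [ArIsMa] or [DaLe, §3]). We write $|g|:=\|g0\|=\|g^{-1}0\|$ and
$$\rho(g,x):=\log\frac{d\mu\circ g}{d\mu}(x)=\langle x,g^{-1}0\rangle-\tfrac12|g|^2. \tag{1-1}$$
The corresponding cocycle of $\widehat\alpha^t$ is denoted by $\rho_t$. Moving the origin of $H$ replaces each $\widehat\alpha^t$ with an isomorphic action.

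We need two classical results. The first is the pointwise convergence theorem for symmetric diffusion semigroups [St, Chapter III], applied to the Ornstein–Uhlenbeck semigroup.

**Theorem A.** *If $F\in L^2(\mu)$ then $\int F\big(\sqrt{1-k^{-2}}\,x+k^{-1}x'\big)\,d\mu(x')\to F(x)$ as $k\to\infty$ for a.e. $x$.*

The second follows from the logarithmic concavity of Gaussian measures [Bo].

**Theorem B.** *If $E\subset X$ is a convex Borel set then the function $h\mapsto\mu_h(E)$ is logarithmically concave on $H$.*

### 1.2. Types

Consider a nonsingular $G$-action on a standard probability space $(Z,\zeta)$, with logarithmic Radon–Nikodym cocycle $\rho$. It is *totally dissipative* if $\sum_ge^{\rho(g,z)}<\infty$ a.e., and *conservative* if this series diverges a.e. It is semifinite if and only if $\rho(g,z)=\psi(z)-\psi(gz)$ for a measurable *transfer function* $\psi$. For example, $\sup_g\rho(g,z)$ is a transfer function whenever it is finite a.e. The action is *of type $III$* if it has no nonzero absolutely continuous $\sigma$-finite invariant measure.

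The Maharam extension $g(z,s):=(gz,s+\rho(g,z))$ preserves $\zeta\otimes e^{-s}ds$. The action is *of type $III_1$* if no invariant function of this extension depends on $s$. Type $III_1$ implies type $III$, and type $III$ implies conservativeness. See [Sc] and [HaOs] for Krieger's classification.

A *return to* $A\subset Z$ is a pair $(g,z)$ with $z\in A$ and $gz\in A$. Assertions about all returns are understood modulo a null set of $z$.

**Lemma 1.1.** *If an action is not of type $III_1$ then there are a set $A$ of positive measure and a nonempty open interval $I$ such that $\rho(g,z)\notin I$ for all returns to $A$.*

*Proof.* Take a bounded invariant function $F(z,s)$ that depends on $s$. After a convolution in $s$ we may assume that it is continuous in $s$. There are rationals $s_0,\beta$ and an interval $I$ with rational endpoints such that
$$A:=\{z\mid F(z,s_0)<\beta<F(z,s_0+u)\text{ for all }u\in I\}$$
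has positive measure. For a return to $A$ we have $F(gz,s_0+\rho(g,z))=F(z,s_0)<\beta$. Hence $\rho(g,z)\notin I$. ∎

### 1.3. The core

**Definition 1.2.** The *core* $K$ of $\alpha$ is the set of $h\in H$ such that $\{gh\mid |g|\le r\}$ is precompact for every $r$.

The core is either empty or a closed invariant affine subspace. It does not depend on the choice of the origin, and the core of $\alpha^t$ is $tK$. Invariant subspaces of this kind appear in [MaVa, Theorem B].

Suppose that $0\in K$. Let $L$ be the closure of $G|_K$ in the isometry group of $K$, with the topology of pointwise convergence. The Arzelà–Ascoli theorem, applied to $g$ and $g^{-1}$ together, shows that the sets $L_r:=\{l\in L\mid\|l0\|\le r\}$ are compact. Thus $L$ is locally compact and second countable. We denote its left Haar measure by $dl$ or $\rm vol$.

Formula (1-1) defines a Borel function $\rho(l,x)$ on $L\times X$. For each $g\in G$,
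$$\rho(lg,x)=\rho(l,gx)+\rho(g,x)\quad\text{for a.e. }(l,x).\tag{1-2}$$
We set
$$S(x):=\int_Le^{\rho(l,x)}\,dl .$$
The action $\alpha$ is *proper* if the sets $\{g\in G\mid|g|\le r\}$ are finite. In this case $K=H$, the group $L$ is discrete, and $S$ is a constant multiple of $\sum_ge^{\rho(g,x)}$.

## 2. The dichotomy

### 2.1. Perturbation of long returns

Let $G$ act on a standard probability space $(Y,\nu)$ preserving $\nu$. Put $(Z,\zeta):=(X\times Y,\mu\otimes\nu)$ and write $z=(x,y)$.

**Proposition 2.1.** *Let $\zeta(A)>0$, and let $I\subset\mathbb R$ be a nonempty open set such that $\rho(g,x)\notin I$ for all returns to $A$. Then there are $B\subset A$ with $\zeta(B)>0$ and $R\ge1$ such that*
$$|g|\le R\ \text{ for all returns }(g,z)\text{ to }B\text{ with }|\rho(g,x)|\le1.\tag{2-1}$$
*If $I$ is periodic then the restriction $|\rho(g,x)|\le1$ can be dropped.*

*Proof.* Let $p$ be the infimum of the normal probabilities $\mathcal N_{a,\sigma^2}(I)$ over $\frac12\le\sigma\le1$ and $|a|\le2$. If $I$ is periodic we allow all $a\in\mathbb R$. In both cases $p>0$. Choose $\epsilon>0$ with $\epsilon+2\sqrt\epsilon<p$.

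Put $r_k:=\sqrt{1-k^{-2}}$. By Theorem A, applied for each $y$, the set
$$B:=\big\{(x,y)\in A\ \big|\ \mu\{x'\mid (r_kx+k^{-1}x',y)\notin A\}<\epsilon\text{ for all integers }k\ge R\big\}$$
has positive measure for some $R\ge1$.

Suppose that $|g|>R$ and that the set $C$ of $z\in B\cap g^{-1}B$ with $|\rho(g,x)|\le1$ has positive measure. (In the periodic case take $C:=B\cap g^{-1}B$.) Let
$$k:=\lceil|g|\rceil,\qquad r:=r_k,\qquad x^*:=rx+k^{-1}x',\qquad z^*:=(x^*,y).$$
Then $\frac12\le|g|/k\le1$ and $1-r\le k^{-2}$. For a.e. $(x,x')$,
$$gx^*=r\,gx+k^{-1}(\pi_gx'+v),\qquad\text{where }v:=k(1-r)c_g,\quad\|v\|\le1,$$
$$\rho(g,x^*)=r\rho(g,x)-\tfrac{1-r}2|g|^2+k^{-1}\langle x',g^{-1}0\rangle .$$

Fix a typical $z\in C$ and let $x'$ have distribution $\mu$.

- Since $z\in B$, the probability that $z^*\notin A$ is less than $\epsilon$.
- The vector $\pi_gx'+v$ has distribution $\mu_v$, and $\mu_v(N)\le\|\exp_v\|_2\sqrt{\mu(N)}\le2\sqrt{\mu(N)}$ for each Borel set $N$. Since $gz\in B$, the probability that $gz^*\notin A$ is at most $2\sqrt\epsilon$.
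- The variable $\rho(g,x^*)$ is normal with standard deviation $|g|/k$. If $|\rho(g,x)|\le1$ then its mean lies in $[-2,2]$. So it falls into $I$ with probability at least $p$.

Thus, for a set of $(z,x')$ of positive measure, $(g,z^*)$ is a return to $A$ with $\rho(g,x^*)\in I$. As $(z,x')\mapsto z^*$ carries $\zeta\otimes\mu$ to $\zeta$, this contradicts the assumption. ∎

Call a family $(g_i)$ *$R$-separated* if $\|g_i0-g_j0\|>R$ for $i\ne j$. For $n\in\mathbb Z$ put
$$\theta_n(g):=\zeta\{z\in B\mid|\rho(g,x)-n|<1\}.$$

**Lemma 2.2.** *If (2-1) holds then*
$$\sum_i\theta_n(g_i)\le5e^{-n}\tag{2-2}$$
*for each $R$-separated family. Moreover, each bounded subset of $G0$ is covered by finitely many closed balls of radius $R$.*

*Proof.* We have $|g_j^{-1}g_i|=\|g_i0-g_j0\|$. So, by (2-1), the sets $g_i(B\times[0,1])$ are pairwise disjoint in the Maharam extension. The part of $B\times[0,1]$ on which $|\rho(g_i,x)-n|<1$ has invariant measure $(1-e^{-1})\theta_n(g_i)$. It is mapped by $g_i$ into $Z\times(n-1,\infty)$, a set of measure $e^{1-n}$. This gives (2-2).

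Given $r$, there is $M$ such that $\sum_{|n|\le M}\theta_n(g)\ge\zeta(B)/2$ whenever $|g|\le r$. By (2-2), the $R$-separated families of such elements have bounded cardinality. A maximal one provides the cover. ∎

### 2.2. Existence of the core

Weak limits of affine isometries were already used for the type problem in [MaVa]. We need the following geometric fact.

**Proposition 2.3.** *If each bounded subset of $G0$ is covered by finitely many closed balls of a fixed radius $R$ then $K\ne\emptyset$.*

*Proof.* Call $(v,d)$ a *limit pair* for $h\in H$ if there are $g_n\in G$ such that $\sup_n|g_n|<\infty$, $g_nh\to v$ weakly and $\|g_nh-v\|^2\to d$. Let $D(h)$ be the supremum of all such $d$. The function $D$ is $G$-invariant, and $K=\{D=0\}$. Passing to subsequences, we see that
$$\sqrt{D(h)}\le\sqrt{D(h')}+2\|h-h'\|.$$
If $(v,d)$ is a limit pair for $0$ then infinitely many $g_n0$ lie within distance $R$ of a single point $p$. Hence $d+\|v-p\|^2\le R^2$. Thus $D(0)\le R^2$, and $D$ is finite and continuous.

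Let $(v,d)$ be a limit pair for $h$ along $(g_n)$, and let $(v',d')$ be a limit pair for $v$ along $(k_m)$. For fixed $m$, the vectors $k_mg_nh=k_mv+\pi_{k_m}(g_nh-v)$ converge weakly to $k_mv$, and
$$\|k_mg_nh-v'\|^2\to d+\|k_mv-v'\|^2 .$$
The weak topology is metrizable on bounded sets. A diagonal sequence therefore shows that $(v',d+d')$ is a limit pair for $h$. Consequently
$$d+D(v)\le D(h).$$

If $D(h)>0$, choose $(v,d)$ with $d\ge\frac34D(h)$ and put $h':=g_n^{-1}v$ for a large $n$. Then $D(h')\le D(h)/4$ and $\|h'-h\|\le2\sqrt{D(h)}$. Iteration either reaches $K$ or produces a Cauchy sequence whose limit is in $K$. ∎

### 2.3. Two lemmas on the group $L$

In this subsection $0\in K$.

**Lemma 2.4.** *Let $\theta:L\to[0,1]$ be lower semicontinuous. If $\sum_i\theta(g_i)\le C$ for each finite $R$-separated family in $G$ then $\int_L\theta\,dl\le2C\,{\rm vol}(L_R)$.*

*Proof.* By density and semicontinuity, the assumption extends to $R$-separated families in $L$. Let $Q\subset L$ be compact. Choose successively $l_i\in Q_i:=Q\setminus\bigcup_{j<i}l_jL_R$ with $\theta(l_i)\ge\frac12\sup_{Q_i}\theta$. The $l_i$ are $R$-separated, so $Q$ is exhausted in finitely many steps. Hence $\int_Q\theta\,dl\le\sum_i2\theta(l_i)\,{\rm vol}(L_R)$. ∎

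**Lemma 2.5** (zero-one law). *Let $\varphi:\mathbb R\to[0,\infty)$ be nondecreasing, extended to $\pm\infty$ by limits. Then the set*
$$E:=\Big\{x\in X\ \Big|\ \int_L\varphi(\rho(l,x)+u)\,dl<\infty\text{ for all }u\in\mathbb R\Big\}$$
*has measure $0$ or $1$.*

*Proof.* The set $E$ is Borel, and it is $G$-invariant mod $0$ by (1-2). It is convex, because $\rho(l,x)\le\max(\rho(l,x_1),\rho(l,x_2))$ for $x$ in the segment $[x_1,x_2]$.

Suppose that $\mu(E)>0$. By Theorem B, the positive continuous invariant function $\Psi(h):=\mu_h(E)$ is logarithmically concave. So $C:=\{\Psi\ge\Psi(0)\}$ is a closed convex set containing $L0$.

Take $h\in H$. Let $p$ be the point of $C$ nearest to $h$, and let $\xi:=h-p$. The functional $\langle\xi,\cdot\rangle$ is bounded above on $C$. Since
$$\rho(l,x+\xi)=\rho(l,x)+\langle\xi,l^{-1}0\rangle,$$
we get $E+\xi\subset E$. Therefore $\Psi(h)\ge\mu_{p+\xi}(E+\xi)=\Psi(p)\ge\Psi(0)$.

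Thus the concave function $\log\Psi$ is bounded below on $H$, hence constant. As the functions $\exp_h$ are total, $1_E$ is constant a.e. ∎

### 2.4. Invariant measures

For non-critical parameters the next theorem is essentially contained in [MaVa].

**Theorem 2.6.** *The action $\widehat\alpha$ is either semifinite or of type $III$. It is semifinite if and only if $K\ne\emptyset$ and, with the origin in $K$, $S<\infty$ a.e. If $\widehat\alpha$ is ergodic then it is not of type $III_\lambda$ for any $0<\lambda<1$.*

*Proof.* Suppose that $0\in K$ and $S<\infty$ a.e. Let $\kappa_x$ be the distribution of $\rho(\cdot,x)$ with respect to the probability $S(x)^{-1}e^{\rho(l,x)}dl$. Right translations multiply $dl$ by constants. So, by (1-2), $\kappa_{gx}$ is the translate of $\kappa_x$ by $-\rho(g,x)$. The least median of $\kappa_x$ is therefore a transfer function.

Now suppose that $\widehat\alpha$ is not of type $III$, or is ergodic of type $III_\lambda$. In the first case $\rho$ is a coboundary on an invariant set of positive measure. In the second case it is a coboundary modulo $\mathbb Z\log\lambda$. Take a set $A$ of positive measure on which the transfer function is almost constant. The values of $\rho$ on returns to $A$ then avoid a nonempty periodic open set.

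Proposition 2.1, with trivial $Y$, gives $B$ and $R$ such that $|g|\le R$ for all returns to $B$. By Lemma 2.2 and Proposition 2.3, $K\ne\emptyset$. Move the origin into $K$ and choose $B$ and $R$ anew.

The function $\theta(l):=\int_Be^{\rho(l,x)}d\mu(x)$ is continuous, and $\theta(g)=\mu(gB)$ for $g\in G$. For an $R$-separated family the sets $g_iB$ are disjoint. By Lemma 2.4, $\int_BS\,d\mu<\infty$. By Lemma 2.5 with $\varphi=\exp$, we get $S<\infty$ a.e. Hence $\widehat\alpha$ is semifinite, and all the assertions follow. ∎

### 2.5. Type $III_1$

**Theorem 2.7.** *Suppose that $\widehat\alpha$ is not of stable type $III_1$. Then $K\ne\emptyset$, and $\widehat\alpha^t$ is semifinite for each $t>1$. If $L$ is unimodular then $\widehat\alpha$ itself is semifinite.*

*Proof.* Choose $Y$ such that the action on $X\times Y$ is not of type $III_1$. By Lemma 1.1, Proposition 2.1, Lemma 2.2 and Proposition 2.3, $K\ne\emptyset$. Move the origin into $K$ and apply the first three of these statements again.

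The map $l\mapsto\rho(l,\cdot)\in L^2(\mu)$ is continuous, so the functions $\theta_n$ are lower semicontinuous on $L$. By (2-2) and Lemma 2.4,
$$\int_B{\rm vol}\{l\mid|\rho(l,x)-n|<1\}\,d\zeta\le10\,{\rm vol}(L_R)\,e^{-n},\qquad n\in\mathbb Z .$$
Fix $t>1$ and let $\varphi(u):=\min(1,e^{tu})$. Then $\sum_{n\in\mathbb Z}\varphi(n+u)e^{-n}<\infty$ for each $u$. So the set $E$ of Lemma 2.5 has positive, hence full, measure:
$$\int_L\min(1,e^{t\rho(l,x)})\,dl<\infty\quad\text{for a.e. }x.\tag{2-3}$$

We will use the following observation twice. Let $\Lambda$ be a finite invariant function of a Maharam extension. Suppose that $\Lambda(x,\cdot)$ is continuous and nondecreasing, with $\Lambda(x,-\infty)=0<\Lambda(x,+\infty)$. Let $s(x)$ be the least $s$ with $\Lambda(x,s)=\frac12\min(1,\Lambda(x,+\infty))$. Then $-s(x)$ is a transfer function.

*The unimodular case.* By (1-2), the function $\Lambda(x,s):=\int_L\varphi(\rho(l,x)+s)\,dl$ is invariant. By (2-3), it has the other required properties. So $\widehat\alpha$ is semifinite.

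*The general case.* The cocycle $\rho_t$ is measurable with respect to the Gaussian factor determined by $K$, so we may assume that $H=K$. Each $l\in L$ then defines a transformation $\tilde l$ of $X\times\mathbb R$, namely the Maharam extension of its Gaussian transformation with parameter $t$.

Since $\rho_t\le t\rho$, it follows from (2-3) that there is a probability $\mu'\sim\mu$ with
$$\iint\min(1,e^{\rho_t(l,x)})\,dl\,d\mu'(x)<\infty .$$
Let $\beta:=\mu'\otimes{\rm Leb}|_{[0,1]}$ and $\eta:=\int_L\tilde l_*\beta\,dl$. The measure $\eta$ is absolutely continuous, and it is $G$-invariant because $dl$ is left invariant. Hence $\eta=\Theta\cdot(\mu\otimes e^{-s}ds)$ for an invariant function $\Theta$ with values in $[0,+\infty]$.

If $\mu(C)>0$ then $\eta(C\times\mathbb R)>0$. So $\Theta(x,\cdot)$ is not a null function for a.e. $x$. Also,
$$\int_X\int_{-\infty}^0\Theta\,ds\,d\mu=\int_{\{s\le0\}}e^s\,d\eta\le e\iint\min(1,e^{\rho_t})\,dl\,d\mu'<\infty .$$
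The observation now applies to $\Lambda(x,s):=\int_{-\infty}^s\min(1,\Theta(x,u))\,du$. Thus $\widehat\alpha^t$ is semifinite. ∎

*Proof of Theorem 0.1.* Let $t_c$ be the infimum of those $t>0$ for which $\widehat\alpha^t$ is not of stable type $III_1$. The first assertion follows from Theorem 2.7.

If $\alpha$ is proper then $L$ is discrete, hence unimodular. So $\widehat\alpha^t$ is either of stable type $III_1$ or semifinite. By Theorem 2.6, the latter means that it is totally dissipative.

Let $\pi$ be mixing and let $\alpha$ have no fixed point. If $K=\emptyset$ then every $\widehat\alpha^t$ is of stable type $III_1$. Otherwise $K$ contains two points $h\ne h'$, and the set $\{\pi_g(h-h')\mid|g|\le r\}$ is precompact. As $\pi$ is mixing, only finitely many $g$ satisfy $|g|\le r$. So $\alpha$ is proper. ∎

**Remark 2.8.** Invariant functions and measures do not change if a group is replaced with a dense subgroup. Hence the first assertion of Theorem 0.1 holds for continuous actions of locally compact second countable groups, with types defined as in §1.2. In particular, the alternative $III_0$ in [MaVa, Theorem D] does not occur.

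## 3. An ergodic Gaussian action of type $III_0$

### 3.1. Weights

Call $\alpha$ *discrete* if each ball contains only finitely many points of $G0$. Then $0\in K$, and the stabilizers $U_v\subset L$ of the points $v\in G0$ are compact and open. Define the *weight* of $v$ by
$$w_v:=\frac{{\rm vol}(U_v)}{{\rm vol}(U_0)}\exp_v .$$
Conjugation by $g$ multiplies $\rm vol$ by a constant, and $\exp_{gv}(gx)=\exp_v(x)/\exp_{g^{-1}0}(x)$. Therefore
$$w_{gv}(gx)=\frac{w_v(x)}{w_{g^{-1}0}(x)},\qquad\text{in particular}\qquad w_{g0}(gx)\,w_{g^{-1}0}(x)=1.\tag{3-1}$$
The set $\{l\mid lv=0\}$ is a left coset of $U_v$, so $S={\rm vol}(U_0)\sum_vw_v$. By Theorem 2.6, $\widehat\alpha$ is semifinite if and only if $\sum_vw_v<\infty$ a.e. In this case we call $\alpha$ semifinite too.

### 3.2. Products of trees

**Lemma 3.1.** *Let $\epsilon,M>0$. There are discrete semifinite actions of solvable groups $\Gamma_j$ on spaces $H_j$, $j\ge J$, subsets $\Omega_j$ of their Gaussian spaces with $\prod_j\mu(\Omega_j)>1-\epsilon$, and a homomorphism $\chi$ of $\Gamma:=\bigoplus_j\Gamma_j$ onto $\mathbb Z$, such that the product action of $\Gamma$ on $\bigoplus_jH_j$ satisfies the following.*

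(a) *If $\gamma0=0$ then $\chi(\gamma)=0$. If $\gamma0\ne0$ then $|\gamma|>M$.*

(b) *If $(\gamma,x)$ is a return to $\prod_j\Omega_j$ and $\gamma0\ne0$ then $|\rho(\gamma,x)|>M$.*

(c) *Each $(\ker\chi)$-invariant measurable function is $\Gamma$-invariant.*

*Proof.* Consider the tree in which each vertex has one parent and $q$ children. Fix a root $o$. Let $\rm ht$ be the height function, equal to $0$ at $o$ and to $1$ at its parent. The solvable Baumslag–Solitar group $BS(1,q)$ acts on this tree, transitively on vertices and preserving the parent relation.

Given $\ell>0$, identify a vertex $v$ with $\ell$ times the signed indicator of the path from $o$ to $v$, a vector in the $\ell^2$-space of the edges. We obtain a discrete affine action with $\|v\|^2=\ell^2d(o,v)$. The stabilizer of a vertex has index $q$ in that of its parent. Hence $w_v=q^{{\rm ht}(v)}\exp_v$. The weights of the neighbors of $o$ are independent.

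Put $\Phi:=\mathcal N_{0,1}((\ell/2,\infty))\asymp\ell^{-1}e^{-\ell^2/8}$. For fixed $q$ and $a>0$, as $\ell\to\infty$,
$$\mu(w_{\rm parent}\ge a)\sim\Phi\sqrt{q/a},\qquad q\,\mu(w_{\rm child}\ge a)\sim\Phi\sqrt{q/a},$$
$$\sum_{d(o,v)\ge2}\int\sqrt{w_v}\,d\mu\le\sum_{d\ge2}\big((q+1)\sqrt q\,e^{-\ell^2/8}\big)^d=o(\Phi).$$
In particular, the action is semifinite for large $\ell$.

For $j\ge4$, the $j$-th *block* $(\Gamma_j,H_j)$ is the direct product of $\lceil(j\sqrt q\,\Phi)^{-1}\rceil$ copies of this action, with $q=q_j:=2^{3^j}$ and $\ell=\ell_j\ge j$. Its *candidates* are the non-root vertices of all its trees. By the above estimates and Markov's inequality, we can take $\ell_j$ so large that the block is semifinite and the following hold.

- For each $a\in\{j^{-1/2},\frac12,1,2,j^{1/2}\}$, the expected number of parents of roots with weight at least $a$ equals $a^{-1/2}/j$ up to a relative error of $1\%$. The same is true for children of roots.
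- The expected number of all other candidates with weight at least $j^{-1/2}$ is at most $j^{-2}$.

Let $\Omega_j$ be the following event: at most one candidate has weight at least $j^{-1/2}$, and if there is one, it is adjacent to a root and has weight at most $j^{1/2}$. Then
$$1-\mu(\Omega_j)=O(j^{-3/2})+O(j^{-2})+O(j^{-5/4}).$$
So $\prod_{j\ge J}\mu(\Omega_j)>1-\epsilon$ for large $J$.

Let $\chi(\gamma)$ be the sum of ${\rm ht}(\gamma^{-1}o)$ over all trees. This is a homomorphism, and (a) holds if $J>M$.

(b) Consider a return $(\gamma,x)$ to $\Omega_j$ and a tree of this block in which $v:=\gamma^{-1}o\ne o$. Both factors in the second identity of (3-1) are at most $j^{1/2}$. Hence $j^{-1/2}\le w_v(x)\le j^{1/2}$. It follows that there is only one such tree in the block and that $v$ is adjacent to $o$. The block thus contributes $\pm\log q_j$ to $\rho$, with an error of at most $\frac12\log j$.

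If $j$ is the last block in which the origin is moved then
$$|\rho(\gamma,x)|\ge\log q_j-\sum_{i<j}\log q_i-j\log j\ge\tfrac{\log2}2\,3^j-j\log j .$$
This exceeds $M$ when $J$ is large.

(c) Take a large $n$ and consider only the blocks with $n\le j\le1.1n$. For a tree $k$ in these blocks, let $C_k$ be the event that the parent of its root has weight in $[1,2)$ while all other candidates of these blocks have weight less than $\frac12$.

The expected number of parents with weight in $[1,2)$ is at least $\sum_j1/(4j)$. The expected number of candidates with weight at least $\frac12$ is at most $\sum_j4/j<\frac12$. By independence of the weights adjacent to roots, the disjoint union $C:=\bigsqcup_kC_k$ satisfies
$$\mu(C)\ge\frac12\sum_j\frac1{4j}-\sum_j\frac1{j^2}>\frac1{100}.$$

Let $q(k)$ be the parameter $q$ of the tree $k$. For $1\le i\le q(k)$ choose $\gamma_{k,i}\in\Gamma$ that acts only on this tree and sends the root to its $i$-th child. It sends the parent to the root, so $\chi(\gamma_{k,i})=1$.

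By (3-1), on $\gamma_{k,i}C_k$ this child is the only candidate of weight at least $\frac12$. Therefore the sets $\gamma_{k,i}C_k$ are pairwise disjoint. Also $e^{\rho(\gamma_{k,i},x)}\ge1/q(k)$ on $C_k$. Hence, for each $\phi\in L^1(\mu)$,
$$\sum_k\frac1{q(k)}\sum_i\int_{C_k}|\phi\circ\gamma_{k,i}|\,d\mu\le\sum_{k,i}\int_{\gamma_{k,i}C_k}|\phi|\,d\mu\le\|\phi\|_1.\tag{3-2}$$

Let $F$ be bounded and $(\ker\chi)$-invariant. The function $F':=F\circ\gamma$ is the same for all $\gamma$ with $\chi(\gamma)=1$. Let $F_0$ depend on finitely many blocks. For large $n$ it is invariant under all $\gamma_{k,i}$, so (3-2) applied to $F-F_0$ gives
$$\int_C|F'-F|\,d\mu\le2\|F-F_0\|_1 .$$
As $n\to\infty$, the set $C$ becomes asymptotically independent of $|F'-F|$. Thus $\|F'-F\|_1\le200\|F-F_0\|_1$. The right-hand side can be made arbitrarily small, so $F'=F$. ∎

### 3.3. The inductive step

An action $(G',H')$ *extends* $(G,H)$ if $G$ is a subgroup of $G'$ and $H$ is a closed $G$-invariant linear subspace of $H'$ carrying the given action. Functions on $X$ are then regarded as functions on $X'$.

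**Lemma 3.2.** *Let $(G,H)$ be a discrete semifinite action of a solvable group. Let $n\in\mathbb N$, $\epsilon>0$, and let $\mathcal F$ be a finite set of zero mean unit vectors in $L^2(X)$. There are a discrete semifinite extension $(G',H')$ with $G'$ solvable and a set $A'\subset X'$ of measure greater than $1-\epsilon$ such that:*

(i) *all points of $G'0\setminus G0$ have norm at least $n$;*

(ii) *if $(g',x')$ is a return to $A'$ with $|\rho(g',x')|\le1$ then $g'$ coincides on $H$ with an element of $G$;*

(iii) *$|\langle F,\phi\rangle|\le2n^{-1/2}\|F\|_2$ for all $\phi\in\mathcal F$ and all $G'$-invariant $F\in L^2(X')$.*

*Proof.* We take $n$ copies of the action, suppress the returns in all but one of them, and let the group of Lemma 3.1 permute the copies.

*The copies.* Let $O:=G0$ and
$$H_*:=\bigoplus_{i\in\mathbb Z/n\mathbb Z}\big(H\oplus\ell^2(O\times\mathbb Z)\big).$$
The $i$-th factor of $G^n$ acts on the $i$-th summand, by the given action on $H$ and by permutations of $O$. Let $\tau$ permute the summands cyclically and add $1$ to the $\mathbb Z$-coordinate. We get an action of $G_*:=G^n\rtimes\langle\tau\rangle$. It is semifinite, because the sum of the $n$ copies of a transfer function of $(G,H)$ is a transfer function.

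Move the origin of $H_*$ to the point whose $i$-th component is $(0,a\delta_{(0,0)})$ for $i\ne0$ and $(0,0)$ for $i=0$. For $i\ne0$ and $v\in O\setminus\{0\}$ put
$$w'_v:=w_v(x_i)\,e^{a(z_v-z_0)-a^2}.$$
Here $x_i\in X$ and the standard normal variables $z_v$ are the coordinates of the $i$-th summand corresponding to $H$ and to $\delta_{(v,0)}$. Together with $w'_0:=1$, these functions satisfy (3-1) for the $i$-th copy of $G$. We have
$$\sum_{v\ne0}w'_v=e^{-az_0-a^2/2}\sum_{v\ne0}w_v(x_i)e^{az_v-a^2/2}.$$
Given $x_i$, the last sum has expectation $\sum_{v\ne0}w_v(x_i)<\infty$. So $\sum_{v\ne0}w'_v\to0$ in probability as $a\to\infty$.

Fix $a\ge n$ such that the event $A_1$ that $\sum_{v\ne0}w'_v<1$ for all $i\ne0$ has measure greater than $1-\epsilon/3$. Let $\psi$ be a transfer function of $(G_*,H_*)$ for the new origin. Choose $M_0$ such that $A_2:=\{|\psi|\le M_0\}$ has measure greater than $1-\epsilon/3$.

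*The extension.* Apply Lemma 3.1 with $\epsilon/3$ and $M:=2M_0+n+1$. Let $\gamma\in\Gamma$ act on $H_*$ as $\tau^{\chi(\gamma)}$. For $N$ to be chosen below, put
$$G':=G^n\rtimes\bigoplus_{j\le N}\Gamma_j,\qquad H':=H_*\oplus\bigoplus_{j\le N}H_j,\qquad A':=(A_1\cap A_2)\times\prod_{j\le N}\Omega_j .$$
We identify $(G,H)$ with its copy number $0$. The new action is semifinite, since both summands are. For $g'=(g_i)_i\gamma$, the point $g'0$ is determined by its components $g_i0$ and $\gamma0$, because $\gamma0$ determines $\chi(\gamma)$ by (a). So the action is discrete.

(i) If $\gamma0=0$ and $g_i0=0$ for all $i\ne0$ then $g'$ coincides with $g_0$ on $H$. In all other cases $|g'|\ge\min(M,a)\ge n$.

(ii) Let $(g',x')$ be a return to $A'$ with $|\rho|\le1$. If $\gamma0\ne0$ then (b) gives $|\rho|>M-2M_0>1$. Hence $\gamma0=0$ and $\chi(\gamma)=0$. By (3-1) and the definition of $A_1$, we have $g_i0=0$ for each $i\ne0$.

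(iii) First let $N=\infty$, and let $F$ be invariant. The group $\ker\chi$ acts trivially on $H_*$. By (c), applied with the $H_*$-coordinates fixed, $F$ is invariant under $\Gamma$ acting on the tree coordinates alone. Hence it is also invariant under $\tau$ acting alone.

The transformation $\tau^n$ fixes the coordinates $x_i$. On the coordinates of the spaces $\ell^2(O\times\mathbb Z)$ it is a Bernoulli shift with respect to an equivalent measure. So $F$ does not depend on the latter coordinates, and it is invariant under the cyclic permutation of the independent variables $x_i$. Therefore
$$|\langle F,\phi\rangle|=\Big|\Big\langle F,\frac1n\sum_i\phi(x_i)\Big\rangle\Big|\le n^{-1/2}\|F\|_2 .$$
On this space, the invariant $\sigma$-algebras of the groups with finite $N$ decrease to that of the group with $N=\infty$. The conditional expectations of the finitely many $\phi\in\mathcal F$ converge in $L^2$. This yields (iii) for a large finite $N$. ∎

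### 3.4. Proof of Theorem 0.2

Types $III_\lambda$, $0<\lambda<1$, are excluded by Theorem 2.6, and type $I$ is excluded because $\mu$ is nonatomic. Weakly mixing orthogonal representations give type $II_1$. Rational translations of $\mathbb R$ give type $II_\infty$. For type $III_1$ see [DaLe, Theorem 3.7]. It remains to realize type $III_0$.

Start with the trivial group $G_1$ acting on $H^{(1)}:=\mathbb R$. Apply Lemma 3.2 to $(G_n,H^{(n)})$ with the parameters $n$, $2^{-n-1}$ and $\mathcal F_n$. We obtain $(G_{n+1},H^{(n+1)})$ and a set $A^{(n+1)}\subset X^{(n+1)}$. The finite sets $\mathcal F_n$ are chosen to increase, with union dense among the zero mean unit vectors of each $L^2(X^{(k)})$. The amenable group $G:=\bigcup_nG_n$ acts on the completion $H$ of $\bigcup_nH^{(n)}$. This action $\alpha$ is discrete by (i).

*$\widehat\alpha$ is ergodic.* Let $F\in L^2(X)$ be invariant. The group $G_n$ acts linearly on $H\ominus H^{(n)}$, so the conditional expectation of $F$ on $X^{(n)}$ is $G_n$-invariant. By (iii), $F$ is orthogonal to $\bigcup_n\mathcal F_n$. Hence $F$ is constant.

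*$\widehat\alpha$ is not of type $III_1$.* The set $A:=\bigcap_{n\ge2}A^{(n)}$ has positive measure. Let $(g,x)$ be a return to $A$ with $g\in G_{n+1}$ and $|\rho(g,x)|\le1$. By (ii), $g$ coincides on $H^{(n)}$ with an element of $G_n$. This element gives a return to $\bigcap_{k\le n}A^{(k)}$ with the same value of $\rho$. Descending to $G_1$, we get $\rho(g,x)=0$. So $\frac12$ is not an essential value of $\rho$.

*$\widehat\alpha$ is not semifinite.* Otherwise $\sum_vw_v<\infty$ a.e. By (3-1), the ratio of the two largest weights is then an invariant function. Its distribution has no atoms, because $\log(w_v/w_{v'})$ is a nondegenerate normal variable for $v\ne v'$. This contradicts ergodicity.

By Theorem 2.6, the only remaining type is $III_0$. ∎

## 4. Nonsingular Gaussian transformations

We write $(f,V)^n=(f^{(n)},V^n)$. Theorem 0.3 is contained in the next two propositions.

### 4.1. The type

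**Proposition 4.1.** *If $T_{(f,V)}$ is not of stable type $III_1$ then either $f$ is a $V$-coboundary, or $\|f^{(n)}\|\to\infty$ and $T_{(f,V)}$ is totally dissipative.*

*Proof.* By Theorem 2.7, $K\ne\emptyset$. The locally compact group $L$ has a dense cyclic subgroup. By Weil's lemma, it is either compact or discrete infinite cyclic. In the first case the orbits are bounded, so there is a fixed point and $f$ is a coboundary. In the second case the action is proper, and Theorem 0.1 applies. ∎

### 4.2. Weak mixing does not suffice for ergodicity

Our example is a perturbation, with continuous spectrum, of Edelstein's unbounded recurrent isometry [Ed].

Put $\theta_l:=2\pi\cdot4^{-l^2}$. For $k\ge1$, let $H_k$ be the complex $L^2$-space of independent uniform signs $(\varepsilon_l)_{l>k}$, regarded as a real Hilbert space. Let $V_k$ be the multiplication by $\exp i\big(\theta_k+\sum_{l>k}\varepsilon_l\theta_l\big)$. We set
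$$V:=\bigoplus_kV_k,\qquad f:=\bigoplus_k4^k(V_k1-1).$$
Each multiplier is a one-to-one function of the signs, so $V$ has continuous spectrum. For $n=4^{m^2}$,
$$\|f^{(n)}\|\le\sum_k4^k\|V_k^n-I\|\le2n\sum_{l>m}4^l\theta_l.\tag{4-1}$$
The case $m=0$ shows that $f$ is well defined.

**Proposition 4.2.** *For each $t>0$, the transformation $T:=T_{(tf,V)}$ is conservative and not ergodic.*

*Proof.* A fixed point would have components $-t4^k\cdot1$, which are not square summable. The right-hand side of (4-1) tends to $0$ as $m\to\infty$. By Proposition 4.1, $T$ is of type $III_1$, hence conservative.

Let $x_{k,P}$ be the complex coordinates of $x$ in the Walsh basis $\prod_{l\in P}\varepsilon_l$ of $H_k$, where $P$ runs over the finite subsets of $\{k+1,k+2,\dots\}$. Put
$$Z_k(x):=t4^k+x_{k,\emptyset},\qquad U_k(x):=\sum_{P\ne\emptyset}|x_{k,P}|\prod_{l\in P}2^{-l}.$$
The integrals of $|x_{k,\emptyset}|+U_k$ are bounded in $k$. By Markov's inequality, there is $j\ge1$ such that the set
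$$A:=\{x\mid|x_{k,\emptyset}|+U_k(x)\le t2^k/4\text{ for all }k>j\}$$
has positive measure.

Consider the following condition on $n\in\mathbb Z$ and $k$:
$$|e^{in\theta_l}-1|\le2^{-l}\quad\text{for all }l>k.\tag{4-2}$$
The operator $V_k^n$ is the multiplication by $e^{in\theta_k}\prod_{l>k}(\cos n\theta_l+i\varepsilon_l\sin n\theta_l)$. So (4-2) implies
$$|Z_k(T^nx)-\kappa e^{in\theta_k}Z_k(x)|\le U_k(x),\qquad\text{where }\kappa:=\prod_{l>k}\cos n\theta_l\in[1-4^{-k}/6,\,1].\tag{4-3}$$

Let $x,T^nx\in A$. Condition (4-2) holds for all large $k$. If it holds for some $k>j$ then (4-3) gives $t4^k|1-\kappa e^{in\theta_k}|\le t2^k/2$. Hence
$$|e^{in\theta_k}-1|\le2^{-k}/2+4^{-k}/6\le2^{-k},$$
so (4-2) holds for $k-1$. By descending induction it holds for $k=j$. Now (4-3) yields
$$|Z_j(T^nx)|\le|Z_j(x)|+U_j(x).$$

Thus no power of $T$ takes a point of $A\cap\{|Z_j|+U_j\le M\}$ into $A\cap\{|Z_j|>M\}$. Since $A$ is independent of $(Z_j,U_j)$, both sets have positive measure for large $M$. ∎

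## 5. The critical parameter of a proper action

Let $\alpha$ be proper. By §1.2 and Theorem 2.6,
$$\widehat\alpha^t\text{ is totally dissipative}\iff\sup_g\rho_t(g,x)<\infty\text{ a.e.}\tag{5-1}$$

### 5.1. Proof of Theorem 0.4

We use Duncan's formula [Du] and the innovation theorem [FuKaKu], in the following form.

**Theorem C.** *Let $c$ be a finitely valued random vector in $\mathbb R^d$, and let $(B_s)$ be an independent standard Brownian motion. Put $Z_s:=sc+B_s$ and $m_s:=\mathbb E(c\mid Z_u,\,u\le s)$. Then $\widetilde B_s:=Z_s-\int_0^sm_u\,du$ is a standard Brownian motion, and the mutual information of $c$ and $Z_s$ equals*
$$I(c;Z_s)=\frac12\int_0^s\mathbb E\|c-m_u\|^2du .$$

*The formula.* Let $\omega:=\limsup W(r)/r^2$ and $\Xi_r(x):=\max_{|g|\le r}\langle x,c_g\rangle$. By the Gaussian Poincaré inequality, the variance of $\Xi_r$ is at most $r^2$. Chebyshev's inequality and the Borel–Cantelli lemma along integer $r$ give $\limsup\Xi_r/r^2=\omega$ a.e.

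If $r-1<|g|\le r$ then $\rho_t(g,x)\le t\,\Xi_r(x)-t^2(r-1)^2/2$. So the supremum in (5-1) is finite for $t>2\omega$. Conversely, if $\rho_t(g,x)\le C(x)$ for all $g$ then $t\,\Xi_r\le C+t^2r^2/2$, whence $t\ge2\omega$. Thus $t_{\rm diss}=2\omega$.

*The upper bound.* The estimate $W(r)\le r\sqrt{2\log N(r)}$ recovers the inequality $t_{\rm diss}\le2\sqrt{2\delta}$. It is an equality for trees [ArIsMa, Theorem A].

*The lower bound.* Let $t>t_{\rm diss}$ and $\epsilon>0$. We work with $\widehat\alpha^t$ and put $S_t:=\sum_ge^{\rho_t(g,\cdot)}$. Choose $M$ such that $A:=\{S_t\le M\}$ has measure greater than $1-\epsilon$. Since $\sum_g1/S_t(gx)=1$, the list $\{g\mid g^{-1}x\in A\}$ has at most $M$ elements for a.e. $x$.

Let $\xi$ be uniformly distributed in $\{g\mid|g|\le r\}$. Given $\xi$, let $x$ have distribution $\mu_{tc_\xi}$. The list contains $\xi$ with probability $\mu(A)$. By Fano's inequality,
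$$I(\xi;x)\ge(1-\epsilon)\log N(r)-\log(2M).$$

Apply Theorem C to $c:=c_\xi$ in the linear span of its values. The projection of $tx$ to this span has the same joint law with $\xi$ as $Z_{t^2}$, and the complementary projection is independent of both. Hence
$$2I(\xi;x)=\int_0^{t^2}\mathbb E\|c-m_u\|^2du=\int_0^{t^2}\mathbb E\langle c,c-m_u\rangle\,du=\mathbb E\langle c,\widetilde B_{t^2}\rangle\le t\,W(r).$$
Dividing by $r^2$, we obtain $(1-\epsilon)\delta\le t\omega/2=t\,t_{\rm diss}/4$. Letting $\epsilon\to0$ and $t\to t_{\rm diss}$ gives $t_{\rm diss}\ge2\sqrt\delta$.

*Sharpness of the lower bound.* Let $G=\mathbb Z$ and $\|f^{(n)}\|^2\sim\kappa\log n$ with $\kappa>0$. For instance, this holds if the spectral measure of $f$ has density $|1-z|$ on the circle. Then $\delta=1/\kappa$, and the set $\{f^{(n)}\mid\|f^{(n)}\|\le r\}$ has diameter $d\le(1+o(1))r$.

The Sudakov–Fernique comparison with $N(r)$ independent normal variables of variance $d^2/2$ gives $W(r)\le d\sqrt{\log N(r)}$. So $\omega\le\sqrt\delta$, and $t_{\rm diss}=2\sqrt\delta$. ∎

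### 5.2. Trees at the critical value

Let $G$ be a nonelementary discrete group of automorphisms of a locally finite tree, with $\delta<\infty$. Embed the vertices equivariantly into a Hilbert space so that $\|v-v'\|^2=d(v,v')$. Then $t_{\rm diss}=2\sqrt{2\delta}$ by [ArIsMa, Theorem A]. The critical case was decided there for the Cayley tree of a free group. The additive martingale used in that paper, combined with (5-1), gives the general answer.

**Proposition 5.1.** *The action $\widehat\alpha^t$ is totally dissipative for $t=2\sqrt{2\delta}$.*

*Proof.* Patterson's construction (see [BuMo]) provides a $G$-equivariant $\delta$-conformal family $(m_v)$ of nonzero finite measures on the boundary of the tree. Their common support has at least two points, as $G$ is nonelementary. Take as the origin a vertex $o$ on a geodesic joining two such points.

Let $\partial_v$ be the set of ends of the rays from $o$ that pass through $v$. By conformality, $m_o(\partial_v)=e^{-\delta d(o,v)}m_v(\partial_v)$. By equivariance, there is $c>0$ such that at each $v\in Go$ at least two branches have $m_v$-measure at least $c$. The set $\partial_v$ omits at most one branch. So $m_v(\partial_v)\ge c$ for all $v\in Go$.

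Since $\int\sqrt{\exp_{tv}}\,d\mu=e^{-t^2d(o,v)/8}=e^{-\delta d(o,v)}$ and the increments along distinct edges are independent, the sequence
$$M_n:=e^{\delta n}\sum_{d(o,v)=n}m_o(\partial_v)\sqrt{\exp_{tv}}$$
is a nonnegative martingale. Hence $\sup_nM_n<\infty$ a.e. For $v\in Go$ we have $c\sqrt{\exp_{tv}}\le M_{d(o,v)}$. It remains to apply (5-1). ∎
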